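# Learning Censored Ising Models up to the Exact Computational Threshold via SCONE

Claude

*Autonomous unpublished manuscript*

**Abstract.** An Ising model is censored when an arbitrary, unknown set of its nodes is never observed. Its graph cannot be recovered, but one may still learn to sample its visible nodes. Moitra, Mossel and Sandon showed that this takes polynomial time, in earthmover distance, when the degree $d$ and the interaction strength $\beta$ satisfy $d\beta<1/2$, and that it is hard for general low-temperature models. We locate the transition. Assuming one-way functions, polynomial-time learning is possible **if and only if** $(d-1)\tanh\beta\le 1$. The positive half is unconditional and includes the critical point. It is attained by a sparse nodewise method named SCONE, from $O(\log p)$ samples of the $p$ visible nodes. Strictly below the threshold, accuracy $\varepsilon$ costs $\mathrm{poly}(1/\varepsilon)\log p$ samples and time $p^{O(\log(1/\varepsilon))}$. This exponent is exponentially smaller than the previous one, and it is optimal for statistical query algorithms.

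## 1 Introduction

The Ising model describes pairwise interactions among binary variables. In many applications only part of the system is recorded, and in Boltzmann machines hidden nodes are introduced on purpose. Hidden nodes create interactions of every order among the visible ones, and different graphs can then produce the same data. What remains identifiable is the distribution of the visible nodes. A fully observed model of bounded degree can be reconstructed efficiently at every fixed temperature. For a model with hidden nodes, the range of temperatures at which efficient learning is possible has remained open.

### 1.1 Literature Review

Fully observed models are learned efficiently by the methods of Bresler (2015), Vuffray et al. (2016), and Klivans and Meka (2017). Most results with hidden nodes need structural assumptions. Anandkumar and Valluvan (2013) require a locally tree-like graph. Bresler, Koehler and Moitra (2019) require ferromagnetic interactions and bounded Markov blankets.

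The closest work is that of Moitra, Mossel and Sandon (2021), hereafter MMS, who assume nothing about the location of the hidden nodes. For models on $N$ nodes with $d\beta<1/2$, they learn a sampler with earthmover error $\varepsilon N$ in time $N^{\mathrm{poly}(1/\varepsilon)}$. The condition comes from a Dobrushin-type analysis of Glauber dynamics on the visible nodes. They also prove two lower bounds. General low-temperature models are hard if one-way functions exist. At high temperature, error $o(N)$ is as hard as sparse parity with noise, provided that the learner must output a censored model.

The curve $(d-1)\tanh\beta=1$ is the uniqueness threshold of the $d$-regular tree. It governs the complexity of sampling from a *known* model (Weitz, 2006; Sly, 2010; Sly and Sun, 2014; Chen et al., 2025). Hardness of sampling does not imply hardness of learning, because a learner is given samples. Recently, Risteski and Vuong (2026) proved a transition for learning to sample *fully observed* models at the spectral threshold. Their lower bound concerns total variation distance and graphs of unbounded degree.

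### 1.2 Contributions

We determine, for every $d\ge3$ and $\beta>0$, whether censored Ising models can be learned in polynomial time. Our method is named SCONE (short for **s**parse **co**nditional **n**odewise **e**stimation). First, SCONE succeeds whenever $(d-1)\tanh\beta\le1$, regardless of the number of hidden nodes. The critical case rests on a new transportation inequality. Second, learning is cryptographically hard at every larger $\beta$, even when a constant fraction of the nodes is visible and a constant fraction of the output may be wrong. The main step turns phase gadgets with constant error into gadgets with exponentially small error. Finally, below the threshold we reduce the exponent of the running time from $\mathrm{poly}(1/\varepsilon)$ to $O(\log(1/\varepsilon))$. We match it with a statistical query lower bound that does not restrict the form of the output.

## 2 Preliminaries

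### 2.1 Censored Ising Model

An Ising model on a finite simple graph $G=(V,E)$ is the distribution
$$\mu(\sigma)\propto\exp\Big(\sum_{\{v,w\}\in E}J_{vw}\sigma_v\sigma_w+\sum_{v\in V}h_v\sigma_v\Big),\qquad \sigma\in\{\pm1\}^V .$$
The nodes in $[p]=\{1,\dots,p\}\subseteq V$ are visible, where $p\ge2$. We write $X=(\sigma_1,\dots,\sigma_p)$ and $N=|V|$.

**Definition 1 (Family of distributions).** For $d\ge3$ and $\beta,h>0$, the family $\mathcal G_{p,d}(\beta,h)$ consists of the laws $P$ of $X$ under Ising models with maximum degree at most $d$, $|J_{vw}|\le\beta$ and $|h_v|\le h$. The number of hidden nodes is unrestricted.

We put $\theta=\tanh\beta$ and $\gamma=h+d\beta$. The letters $c$ and $C$ denote positive constants that depend only on $(d,\beta,h)$.

### 2.2 Learning to Sample

**Distance.** The earthmover distance $W(Q,P)$ is the smallest expected Hamming distance over all couplings of $Q$ and $P$.

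**Learners.** Following MMS, a learner receives $n$ independent samples from $P$ and outputs one vector in $\{\pm1\}^p$. Let $Q$ be the law of the output *conditional on the samples*. The error of the learner is $\mathbb E\,W(Q,P)$, so repeating a sample is not a solution. We call the family *learnable* if, for every $\varepsilon>0$, some learner has error at most $\varepsilon p$ and runs in time polynomial in $p$.

MMS measure error and time in terms of $N$ rather than $p$. Our results hold under both conventions, because $p\le N$ always and $N=O(p)$ in our hard instances.

## 3 SCONE and its Range of Validity

Section 3.1 describes the estimator. Section 3.2 shows that it works at every temperature at which an efficient method can work.

### 3.1 Sparse Learning of the Conditional Means

Let $f_i(x)=\mathbb E[X_i\mid X_1=x_1,\dots,X_{i-1}=x_{i-1}]$. SCONE fits a sparse estimate $\widehat f_i$ for each node, clips it to $[-\tanh\gamma,\tanh\gamma]$, and returns
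$$Q(x)=\prod_{i=1}^p\frac{1+x_i\widehat f_i(x)}2. \tag{1}$$
This distribution can be sampled one coordinate at a time, and its probabilities can be evaluated.

The basic version constrains the number of variables in each fit. Fix $i$. For $S\subseteq[i-1]$, let $\widehat f_S$ be the empirical version of $f_S=\mathbb E[X_i\mid X_S]$, set to zero on unobserved patterns. For a sparsity level $s$, take $\widehat f_i=\widehat f_{\widehat S}$, where
$$\widehat S\in\arg\min_{|S|\le s}\ \max_{|T|\le s}\ \|\widehat f_{S\cup T}-\widehat f_S\|_\infty,\qquad S,T\subseteq[i-1]. \tag{2}$$

**Remark 1.** Comparing small sets as in (2) goes back to Bresler, Mossel and Sly (2013), and MMS use it to run Glauber dynamics. We use the factorization (1) instead, so no Markov chain has to contract. The issue is then whether small errors in the factors can accumulate. The next proposition rules this out.

**Proposition 1.** *Suppose $(d-1)\theta\le1$. For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,d,\beta,h)>0$ such that, for every $P\in\mathcal G_{p,d}(\beta,h)$ and every distribution $\nu$,*
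$$\mathrm{KL}(\nu\|P)\le\delta p\quad\Longrightarrow\quad W(\nu,P)\le\varepsilon p .$$
*If $(d-1)\theta<1$, then $W(\nu,P)^2\le Cp\,\mathrm{KL}(\nu\|P)$.*

The second assertion follows from known coupling arguments. These do not give the first, because the total influence of a node is unbounded at the critical point.

### 3.2 The Exact Threshold

**Theorem 1.** *Suppose $(d-1)\tanh\beta\le1$, and let $\varepsilon,\zeta\in(0,1/2)$. There are $s$ and $K$, depending only on $(\varepsilon,d,\beta,h)$, with the following property. For every $P\in\mathcal G_{p,d}(\beta,h)$, if*
$$n\ge K\log(p/\zeta),$$
*then the estimator (1)–(2) satisfies $W(Q,P)\le\varepsilon p$ with probability at least $1-\zeta$. It is computed in time $np^K$.*

**Theorem 2.** *Suppose $(d-1)\tanh\beta>1$, and assume that there is a one-way function secure against polynomial-size circuits. There are $\varepsilon_0,C>0$ such that no polynomial-time learner has error at most $\varepsilon_0p$ on $\mathcal G_{p,d}(\beta,h)$ for all large $p$. This holds even for models with $N\le Cp$.*

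Hence, under this assumption, the family is learnable exactly when
$$\beta\le\operatorname{artanh}\frac1{d-1}.$$
This range is more than twice as long as that of MMS for every $d$. For $d=3$, it ends at $0.549$ rather than $0.167$. Table 1 gives the comparison, including the results of Section 4.

**Table 1.** Guarantees for censored Ising models with arbitrary hidden nodes.

| | MMS | **This paper** |
|---|---|---|
| Learnable range | $d\beta<1/2$ | $(d-1)\tanh\beta\le1$ |
| Hard range | general low-temperature models | all $(d-1)\tanh\beta>1$ |
| Exponent of the running time | $\mathrm{poly}(1/\varepsilon)$ | $O(\log(1/\varepsilon))$ below the threshold |
| High-temperature lower bound | proper learners, $d\ge8$, from sparse parity | any output, $d\ge3$, statistical queries |

**Remark 2.** The gadgets that prove hardness of sampling beyond the threshold have inverse-polynomial error. This is insufficient for Theorem 2. A learner may draw enough samples to see the error, and the error may reveal the cryptographic key. Lemma 6 removes this obstacle.

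## 4 Algorithm and its Properties

The search in (2) is slow, because $s$ is the volume of a ball in $G$. Below the threshold, we make the fit sparse in its *monomials* instead. Section 4.1 describes the algorithm, and Section 4.2 gives its guarantees.

### 4.1 Algorithmic Description

For $u\in[-1,1]^{i-1}$, define
$$A_i(u)=\mathbb E\prod_{j<i}(1+u_jX_j),\qquad B_i(u)=\mathbb E\Big[X_i\prod_{j<i}(1+u_jX_j)\Big],\qquad F_i=B_i/A_i .$$
At a vertex $x$ of the cube, $F_i(x)=f_i(x)$. Near the origin, $F_i(u)=\sum_a\kappa_{i,a}u^a$, where $a$ ranges over multi-indices. Each $\kappa_{i,a}$ is determined by the visible moments $m_S=\mathbb E\prod_{j\in S}X_j$ with $|S|\le|a|+1$. We estimate these coefficients and keep the large ones. We then extrapolate from the origin to $x$ by the interpolation method of Barvinok (2016).

Let $\rho,q,r$ be the constants of Lemma 2 in the Supplementary Materials, and put
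$$L=\frac4\rho,\qquad \varphi(z)=-\frac1L\log\big(1-(1-e^{-L})z\big),\qquad b=\frac{1-e^{-L}/2}{1-e^{-L}}>1 .$$
For a target accuracy $\delta$, let $D$ be the least positive integer with $b^{-D}/(b-1)\le\delta/2$. Set
$$\tau=\tfrac12\big(\delta r^D/4\big)^{1/(1-q)},\qquad w_l=\sum_{j\le D}[z^j]\,\varphi(z)^l ,$$
where $[z^j]$ extracts the coefficient of $z^j$.

**Algorithm 1.**

1. Compute the empirical moments $\widehat m_S$ for $|S|\le D+1$.
2. For each $i$ and each $|a|\le D$, in order of increasing $|a|$, compute
$$\widehat\kappa_{i,a}=\mathbb I\big(a\in\{0,1\}^{i-1}\big)\,\widehat m_{\mathrm{supp}(a)\cup\{i\}}-\sum_{\emptyset\ne S\subseteq\mathrm{supp}(a)}\widehat m_S\,\widehat\kappa_{i,a-\mathbf 1_S}.$$
3. Threshold: $\widetilde\kappa_{i,a}=\widehat\kappa_{i,a}\,\mathbb I(|\widehat\kappa_{i,a}|>\tau)$.
4. Let $\widehat f_i(x)$ be $\sum_{|a|\le D}w_{|a|}\widetilde\kappa_{i,a}x^a$, clipped to $[-\tanh\gamma,\tanh\gamma]$. Output (1).

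**Remark 3.** Step 3 is an $\ell_0$-penalized least squares fit. It works because the coefficients lie in an $\ell_q$ ball with $q<1$, the classical setting for thresholding (Donoho and Johnstone, 1994). The radius of that ball does not depend on $p$ or $N$.

### 4.2 Theoretical Guarantees on the Algorithm

**Theorem 3.** *Suppose $(d-1)\tanh\beta<1$. Let $P\in\mathcal G_{p,d}(\beta,h)$ and $\delta,\zeta\in(0,1/2)$. If $n\ge\delta^{-C}\log(p/\zeta)$, then with probability at least $1-\zeta$, Algorithm 1 satisfies*
$$\max_i\|\widehat f_i-f_i\|_\infty\le\delta,\qquad W(Q,P)\le C\delta p,\qquad \max_x\Big|\log\frac{Q(x)}{P(x)}\Big|\le C\delta p,$$
*and it keeps at most $\delta^{-C}$ monomials per node. It uses $np^{C\log(1/\delta)}$ arithmetic operations.*

Taking $\delta=\varepsilon/(Cp)$ gives a guarantee stronger than closeness in total variation.

**Corollary 1.** *Under the same conditions, $\mathrm{poly}(p/\varepsilon)$ samples and $p^{O(\log(p/\varepsilon))}$ operations suffice to obtain $e^{-\varepsilon}P(x)\le Q(x)\le e^\varepsilon P(x)$ for all $x$, with probability at least $0.99$.*

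Algorithm 1 uses the data only through $p^{O(\log(1/\delta))}$ moments, each to accuracy $\delta^{O(1)}$. It is therefore a statistical query algorithm (Kearns, 1998). A query of tolerance $t$ is a function $\phi:\{\pm1\}^p\to[-1,1]$, answered by any number within $t$ of $\mathbb E_P\phi$. In this model the exponent cannot be improved.

**Theorem 4.** *Let $d\ge3$ and $\beta,h>0$. Fix a sufficiently small $\varepsilon>0$, and let $p$ be sufficiently large. Suppose an algorithm makes $T$ queries of tolerance $t$. Suppose that, for every $P\in\mathcal G_{p,d}(\beta,h)$ with $N\le13p$, it outputs with probability at least $2/3$ a distribution $Q$ with $W(Q,P)\le\varepsilon p$. Then*
$$T/t\ge p^{c\log(1/\varepsilon)}.$$

## 5 Conclusion and Discussion

Assuming one-way functions, the tree uniqueness threshold is the exact boundary of efficient learning for censored Ising models, and the critical point lies on the tractable side. Below the threshold, the cost of learning does not depend on the number of hidden nodes.

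Three questions remain. The constant in Theorem 3 diverges at the threshold, and we do not know the best exponent at the critical point. We also do not know whether Corollary 1 holds there. Finally, Theorem 4 concerns statistical queries, and it would be valuable to extend it to all learners under a standard assumption.

## Supplementary Materials

Auxiliary symbols are local to each section.

### S1 The Tree Recursion

Call an Ising model *admissible* if its degree is at most $d$, $|J_{vw}|\le\beta$, and $|h_v|+\sum_w|J_{vw}|\le\gamma$ for all $v$. For $u\in[-1,1]^V$, let $\mu^u(\sigma)\propto\mu(\sigma)\prod_v(1+u_v\sigma_v)$. Setting $u_v=\pm1$ conditions on $\sigma_v=\pm1$. Let $R_v(u)$ be half the log-odds of $\sigma_v$ under $\mu^u$ after $u_v$ is reset to zero. Then
$$\mathbb E_{\mu^u}\sigma_v=M(R_v(u),u_v),\qquad M(\xi,y)=\frac{\tanh\xi+y}{1+y\tanh\xi}.$$

We recall the recursion of Weitz (2006). Let $w_1,\dots,w_k$ be the neighbors of $v$, and write $J_j=J_{vw_j}$. For $0\le j\le k$, let $\nu_j$ be the model on $G-v$ obtained by adding the field $J_l$ at $w_l$ for $l\le j$, and $-J_l$ for $l>j$. Thus $\nu_k$ and $\nu_0$ are the conditional laws given $\sigma_v=1$ and $\sigma_v=-1$. Define $\mu_j$ like $\nu_j$, but with nothing added at $w_j$. The model $\mu_j$ is admissible, and $w_j$ has degree at most $d-1$ in it.

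Let $Z_j$ be the partition function of $\nu_j$ weighted by $\prod_{w\ne v}(1+u_w\sigma_w)$. Then $e^{2R_v}=e^{2h_v}Z_k/Z_0$. Moreover, $Z_j/Z_{j-1}=(1+z)/(1-z)$ with $z=\tanh(J_j)\,\mathbb E_{\mu_j^u}\sigma_{w_j}$. Therefore
$$R_v(u)=h_v+\sum_{j=1}^k\psi_{\tanh J_j}\big(R^{\mu_j}_{w_j}(u),u_{w_j}\big),\qquad \psi_t=\operatorname{artanh}(tM). \tag{3}$$
In particular, $|R_v|\le\gamma$ and $|f_i|\le\tanh\gamma$. For real $\xi$, $|y|\le1$ and $|t|\le\theta$,
$$\partial_\xi M=1-M^2,\qquad |\partial_\xi\psi_t|=\frac{|t|(1-M^2)}{1-t^2M^2}\le\theta. \tag{4}$$

**Lemma 1.** *Suppose $(d-1)\theta\le1$. There is a sequence $a_\ell\to0$ with the following property in every admissible model. If $u$ and $u'$ agree on the ball of radius $\ell$ around $v$, then $|\mathbb E_{\mu^u}\sigma_v-\mathbb E_{\mu^{u'}}\sigma_v|\le2a_\ell$.*

*Proof.* Put $a_0=2\gamma$ and $a_{\ell+1}=2(d-1)\operatorname{artanh}(\theta\tanh(a_\ell/2))$. This continuous map sends each $a>0$ to a number smaller than $(d-1)\theta a\le a$. Hence $a_\ell\to0$.

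For $|y|<1$ we have $M(\xi,y)=\tanh(\xi+\operatorname{artanh}y)$, while $M$ is constant for $|y|=1$. The quantity $|\partial_\xi\psi_t|$ increases with $|t|$ and decreases with $|M|$. So $\psi_t(\cdot,y)$ varies by at most $2\operatorname{artanh}(\theta\tanh(a/2))$ on an interval of length $a$.

Induction on $\ell$ in (3) now gives $|R_v(u)-R_v(u')|\le a_\ell$ when $\deg v\le d-1$. When $\deg v=d$, it gives the bound $2a_\ell$. Finally, $M$ is 1-Lipschitz in $\xi$. ∎

The first half of the next lemma uses the known passage from real contraction to complex neighborhoods (Peters and Regts, 2019; Shao and Sun, 2021).

**Lemma 2.** *Suppose $(d-1)\theta<1$. There are $\rho\in(0,1/2)$ and $q,r\in(0,1)$ with the following property. In every admissible model, $F=\tanh R_v$ extends holomorphically to*
$$\mathcal U=\{u\in\mathbb C^V:\operatorname{dist}(u_w,[-1,1])<2\rho\text{ for all }w\},$$
*with $|F|\le1$. Its Taylor coefficients at zero satisfy $\sum_a|\kappa_a|^qr^{|a|}\le2$.*

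*Proof.* Fix $\theta'$ with $\theta<\theta'<1/(d-1)$. By (4) and compactness, there are $\eta\in(0,\pi/8)$ and $A\ge1$ such that the following holds for all $|t|\le\theta$. The function $\psi_t$ is holomorphic at every point within coordinatewise distance $\eta$ of $[-\gamma,\gamma]\times[-1,1]$. At these points, $|\psi_t|\le A$, $|\partial_y\psi_t|\le A$ and $|\partial_\xi\psi_t|\le\theta'$. Choose $\rho\le\eta/2$ with
$$(d-1)(\theta'\eta+2A\rho)\le\eta .$$

For $u\in\mathcal U$, let $u^\circ$ be its coordinatewise projection onto $[-1,1]^V$. By induction on $|V|$, (3) defines a holomorphic $R_v$ with $|R_v(u)-R_v(u^\circ)|\le\eta$ whenever $\deg v\le d-1$. For $\deg v=d$, the bound is $2\eta<\pi/4$. Since $|\tanh|\le1$ on the strip $|\operatorname{Im}\xi|\le\pi/4$, the first claim follows.

Next choose $q<1$ with $(d-1)\theta^q<1$. For a power series $g$, put $\|g\|=\sum_a|g_a|^qr^{|a|}$. This functional is subadditive and submultiplicative, and $\|zg\|=|z|^q\|g\|$ for scalars $z$.

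Expand $\psi_t$ at a real point $(\xi,0)$ with $|\xi|\le\gamma$. Its coefficients satisfy $|c_{10}|\le\theta$ and, by Cauchy's estimate, $|c_{jk}|\le A\eta^{-j-k}$. Suppose $g(0)=0$, $\|g\|\le\chi$ and $\chi,r\le\eta/2$. Then
$$\|\psi_t(\xi+g,u_w)-\psi_t(\xi,0)\|\le\theta^q\chi+A'(\chi^2+r),$$
where $A'$ depends only on $A$ and $\eta$. Choose $\chi\le1/8$, and then $r$, so small that $d-1$ times the right side is at most $\chi$.

Induction in (3) gives $\|R_v-R_v(0)\|\le\chi$ when $\deg v\le d-1$. In general it gives the bound $2\chi\le1/4$. The $j$-th Taylor coefficient of $\tanh$ at a real point has modulus at most $(4/\pi)^j$. Hence $\|F\|\le\sum_{j\ge0}\pi^{-j}<2$. ∎

### S2 Proof of Proposition 1

The *weight* of a self-avoiding walk is the product of $\tanh|J_e|$ over its edges. The walk of length zero has weight one. The following coupling is known (see Chen and Feng, 2024). We include its short proof.

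**Lemma 3.** *In any Ising model, the conditional laws given $\sigma_v=1$ and $\sigma_v=-1$ have a coupling with the following property. For every $w$, the probability of disagreement at $w$ is at most the total weight of the self-avoiding walks from $v$ to $w$.*

*Proof.* We use induction on $|V|$. The models $\nu_{j-1}$ and $\nu_j$ of Section S1 differ only in the field at $w_j$, by $2J_j$. So their marginals at $w_j$ are within total variation distance $\tanh|J_j|$, and their conditional laws given $\sigma_{w_j}$ coincide.

Couple the two spins at $w_j$ optimally. If they agree, take the remaining spins equal. Otherwise apply the induction hypothesis at $w_j$ in $G-v$. Gluing these couplings for $j=1,\dots,k$ and taking a union bound proves the claim. ∎

**Step 1: a martingale bound.** Fix an ordering of the visible nodes. Let $c_v$ be the total weight of the self-avoiding walks that start at $v$, end at a visible node, and avoid all earlier visible nodes. Let $\phi$ be 1-Lipschitz for the Hamming distance.

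Conditioning on the earlier nodes deletes them and changes the fields. So, by Lemma 3, the increment at $v$ of the Doob martingale of $\phi(X)$ has conditional range at most $c_v$. Hoeffding's lemma gives $\log\mathbb E_Pe^{z(\phi-\mathbb E_P\phi)}\le z^2\sum_vc_v^2/8$. We now use the entropy inequality
$$\mathbb E_\nu g\le\mathrm{KL}(\nu\|P)+\log\mathbb E_Pe^g. \tag{5}$$
Optimizing over $z$ and applying Kantorovich duality, as in Bobkov and Götze (1999), we get
$$W(\nu,P)^2\le\tfrac12\Big(\sum_vc_v^2\Big)\mathrm{KL}(\nu\|P). \tag{6}$$
If $(d-1)\theta<1$, then $c_v\le1+d\theta/(1-(d-1)\theta)$. This proves the second assertion.

**Step 2: weakening the visible edges.** Now assume only $(d-1)\theta\le1$. At most $dp$ edges have a visible endpoint. Multiply their couplings by $1+t$. Call the resulting model $\mu_{(t)}$, its visible law $P_t$, and its log-partition function $\Lambda(t)$.

Fix $\eta\in(0,1)$. By concavity, $\tanh((1-\eta)\beta)\le(1-\kappa)\theta$, where $\kappa=\eta\beta(1-\theta^2)/\theta\in(0,1)$.

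Consider the self-avoiding walks from $v$ that end at their $k$-th visible node after $v$. None is a prefix of another. The non-backtracking random walk from $v$ follows a given walk of length $l\ge1$ with probability at least $d^{-1}(d-1)^{1-l}$. Hence the sum of $(d-1)^{-l}$ over these walks is at most $d/(d-1)\le3/2$. Each of them uses at least $k$ weakened edges. Their total weight in $\mu_{(-\eta)}$ is therefore at most $\frac32(1-\kappa)^k$.

Order the visible nodes by independent uniform labels in $[0,1]$, and condition on the label $x$ of $v$. Two walks with $k$ and $k'$ visible nodes after $v$ both avoid the earlier nodes with probability at most $(1-x)^{\max(k,k')}\le(1-x)^{(k+k')/2}$. Thus, in $\mu_{(-\eta)}$,
$$\mathbb E[c_v^2\mid x]\le\Big(\frac{3/2}{1-(1-\kappa)\sqrt{1-x}}\Big)^2\le\frac{21}{(\kappa+x)^2}.$$
The last step holds because the denominator is at least $\max(\kappa,x/2)\ge(\kappa+x)/3$. Integrating over $x$ shows that some ordering has $\sum_vc_v^2\le21p/\kappa$. By (6),
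$$W(\nu,P_{-\eta})^2\le\frac{Cp}{\eta}\,\mathrm{KL}(\nu\|P_{-\eta})\qquad\text{for all }\nu. \tag{7}$$

**Step 3: the cost of weakening.** Let $\omega(\eta)$ be the supremum of $|\mathbb E_{\mu_{(t)}}\sigma_v\sigma_w-\mathbb E_\mu\sigma_v\sigma_w|$ over all models in Definition 1, all edges $\{v,w\}$, and all $|t|\le\eta$. We claim that $\omega(\eta)\to0$ as $\eta\to0$.

Condition on the spins outside the ball of radius $\ell+1$ around $v$. Apply Lemma 1 to $\sigma_v$, and then to $\sigma_w$ given $\sigma_v$. This shows that, under $\mu$, the conditional mean of $\sigma_v\sigma_w$ varies by at most $4a_\ell$ with the boundary condition. For a fixed boundary condition, the conditional laws under $\mu_{(t)}$ and $\mu$ have log-density ratio at most $2\eta\beta d^{\ell+3}$ in absolute value. Hence
$$\omega(\eta)\le4a_\ell+\exp(2\eta\beta d^{\ell+3})-1$$
for every $\ell$, which proves the claim.

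For $|t|\le\eta$ we have $|\Lambda'(t)-\Lambda'(0)|\le\beta dp\,\omega(\eta)$. By the Cauchy–Schwarz inequality,
$$\log\sum_x\frac{P(x)^2}{P_{-\eta}(x)}\le\log\sum_\sigma\frac{\mu(\sigma)^2}{\mu_{(-\eta)}(\sigma)}=\Lambda(\eta)+\Lambda(-\eta)-2\Lambda(0)\le2\eta\beta dp\,\omega(\eta).$$
Applying (5) to $g=\log(P/P_{-\eta})$ gives
$$\mathrm{KL}(\nu\|P_{-\eta})\le2\,\mathrm{KL}(\nu\|P)+2\eta\beta dp\,\omega(\eta).$$
Substitute this into (7), once for $\nu$ and once for $P$. The triangle inequality yields
$$W(\nu,P)\le Cp\sqrt{\frac{\mathrm{KL}(\nu\|P)}{\eta p}+\omega(\eta)} .$$
Choosing first $\eta$ and then $\delta$ small enough completes the proof. ∎

### S3 Proofs of Theorems 1 and 3

Clipping cannot increase the error, since $|f_i|\le\tanh\gamma$. If $\|\widehat f_i-f_i\|_\infty\le\delta$ for all $i$, then
$$\mathrm{KL}(Q\|P)\le p\delta^2\cosh^2\gamma,\qquad \max_x\Big|\log\frac{Q(x)}{P(x)}\Big|\le\frac{p\delta}{1-\tanh\gamma}. \tag{8}$$
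The first bound uses the chain rule and bounds each term by the $\chi^2$-divergence $(\widehat f_i-f_i)^2/(1-f_i^2)$. The second follows factor by factor from (1). By Proposition 1, it remains to bound the errors of the $\widehat f_i$.

**Proof of Theorem 1.** Choose $\delta<1$ so that (8) and Proposition 1 give $W(Q,P)\le\varepsilon p$. Put $\iota=\delta/5$, choose $\ell$ with $2a_\ell\le\iota$, and set $s=d^{\ell+1}$.

Every pattern on at most $2s$ coordinates has probability at least $\pi_0=((1-\tanh\gamma)/2)^{2s}$. By Hoeffding's inequality and a union bound, $K\log(p/\zeta)$ samples estimate all patterns on at most $2s+1$ coordinates within $\iota\pi_0/8$, with probability at least $1-\zeta$. On this event, $\|\widehat f_T-f_T\|_\infty\le\iota$ for every $i$ and every $|T|\le2s$.

Let $S^*$ consist of the nodes of $[i-1]$ within distance $\ell$ of $i$, so that $|S^*|\le s$. By Lemma 1, $\|f_T-f_{T'}\|_\infty\le\iota$ whenever $T,T'\subseteq[i-1]$ both contain $S^*$. The criterion in (2) is therefore at most $3\iota$ at $S^*$, and hence at $\widehat S$. Consequently,
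$$\|\widehat f_{\widehat S}-f_i\|_\infty\le\|\widehat f_{\widehat S}-\widehat f_{\widehat S\cup S^*}\|_\infty+\|\widehat f_{\widehat S\cup S^*}-f_{\widehat S\cup S^*}\|_\infty+\|f_{\widehat S\cup S^*}-f_i\|_\infty\le5\iota=\delta .$$
The search examines $p^{O(s)}$ pairs of sets. ∎

**Proof of Theorem 3.** The function $F_i$ equals $\tanh R_i$ with all coordinates outside $[i-1]$ set to zero. So Lemma 2 applies to it.

*Interpolation error.* The function $\varphi$ has nonnegative Taylor coefficients, with $\varphi(0)=0$ and $\varphi(1)=1$. Hence $0\le w_l\le1$. For $|z|\le b$, the number $1-(1-e^{-L})z$ has positive real part and modulus in $[e^{-L}/2,2]$. Thus $\varphi(z)$ lies within $(\log2+\pi/2)/L<\rho$ of $[0,1]$.

For $x\in\{\pm1\}^{i-1}$, the function $z\mapsto F_i(\varphi(z)x)$ is therefore holomorphic and bounded by one on $|z|\le b$. Truncate its Taylor series at degree $D$ and set $z=1$. This gives
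$$\Big|f_i(x)-\sum_{|a|\le D}w_{|a|}\kappa_{i,a}x^a\Big|\le\frac{b^{-D}}{b-1}\le\frac\delta2. \tag{9}$$

*Estimation error.* Put $\iota=(\tau/8)(\rho/4)^D$. Since $D=O(\log(1/\delta))$, we have $\iota\ge\delta^{O(1)}$. By Hoeffding's inequality, with probability at least $1-\zeta$, we have $|\widehat m_S-m_S|\le\iota$ for all $|S|\le D+1$. Assume this event.

Step 2 computes the Taylor coefficients of $\widehat B_i/\widehat A_i$, the ratio of the empirical versions of $B_i$ and $A_i$. Fix $a$ with $|a|\le D$. Restrict to $u$ supported on $\mathrm{supp}(a)$ with $|u_j|\le\rho$. The identities $B_j=A_jF_j$ and $A_{j+1}=A_j(1+u_jF_j)$ hold for real $u$, and hence throughout $\mathcal U$. Since $|F_j|\le1$, they give $|A_i|\ge2^{-D}$.

Both $|\widehat A_i-A_i|$ and $|\widehat B_i-B_i|$ are at most $2^D\iota$. So $|\widehat A_i|\ge2^{-D-1}$, and
$$\Big|\frac{\widehat B_i}{\widehat A_i}-F_i\Big|=\frac{|(\widehat B_i-B_i)-F_i(\widehat A_i-A_i)|}{|\widehat A_i|}\le4^{D+1}\iota .$$
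Cauchy's estimate now yields $|\widehat\kappa_{i,a}-\kappa_{i,a}|\le4^{D+1}\iota\rho^{-D}=\tau/2$.

*Thresholding.* A retained coefficient has $|\kappa_{i,a}|>\tau/2$ and error at most $\tau/2$. A discarded one has error $|\kappa_{i,a}|\le3\tau/2$. In both cases the error is at most $\min(|\kappa_{i,a}|,2\tau)$. By Lemma 2,
$$\sum_{|a|\le D}|\widetilde\kappa_{i,a}-\kappa_{i,a}|\le(2\tau)^{1-q}\sum_{|a|\le D}|\kappa_{i,a}|^q\le2r^{-D}(2\tau)^{1-q}=\frac\delta2 .$$
Together with (9), this gives $\|\widehat f_i-f_i\|_\infty\le\delta$. The other two bounds follow from (8) and Proposition 1.

At most $2r^{-D}(\tau/2)^{-q}\le\delta^{-C}$ coefficients are retained per node. The algorithm computes at most $(p+1)^{D+1}$ moments and as many coefficients. Each costs $O(nD+2^D)$ operations. ∎

### S4 Proof of Theorem 2

We encode the graph of a pseudorandom function, which is the hard distribution of Kearns et al. (1994). Circuits were encoded in censored models by Bogdanov, Mossel and Vadhan (2008) and by MMS. Here the encoding must use the given $d$ and $\beta$, have exponentially small error, and leave a constant fraction of the nodes visible.

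For a vector $x$ of signs, write $\Pi_a(x)=\prod_j(1+ax_j)/2$ and $\overline\Pi_a=(\Pi_a+\Pi_{-a})/2$. We use the following form of Sly's phase gadget.

**Lemma 4 (Cai et al., 2016; Definitions 6–7 and Lemma 9 of the arXiv version).** *Suppose $(d-1)\theta>1$. There is $\alpha_0\in(0,1)$ such that, for every fixed $\iota>0$ and every $t$, some zero-field Ising model has the following properties. It has $\mathrm{poly}(t)$ nodes, degree at most $d$, and all couplings equal to $-\beta$. It has $t$ terminals of degree at most $d-1$, whose joint law $g$ satisfies $e^{-\iota}\le g/\overline\Pi_{\alpha_0}\le e^{\iota}$.*

This is their balanced gadget with both edge weights $e^{-2\beta}$ and vertex weight one, restricted to the terminals on one side. Their two terminal probabilities $q^\pm$ sum to one by spin-flip symmetry, and $\alpha_0=q^+-q^-$.

Fix
$$\iota=\alpha_0/10,\qquad \alpha=\min(\theta\alpha_0/2,\ \tanh h),\qquad \lambda=\frac{1-\theta\alpha\alpha_0}{1+\theta\alpha\alpha_0}<1 .$$
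We build networks from three components.

- A *gadget* is a model from Lemma 4. Put $e=g/\overline\Pi_{\alpha_0}$, an even function with values in $[e^{-\iota},e^\iota]$. Give the gadget an auxiliary label $s\in\{\pm1\}$ through the joint weight $\frac12\Pi_{s\alpha_0}(x)e(x)$. Summing over $s$ recovers $g$.
- A *hub* is an ideal component with a label $s$, any number of terminals, and joint weight exactly $\frac12\Pi_{s\alpha}(x)$.
- A *link of width $t$* matches $t$ terminals of one component to $t$ terminals of another by edges of coupling $\beta$. Each edge contributes a factor proportional to $1+\theta xx'$.

No terminal is used twice, so all degrees in gadgets remain at most $d$.

**Lemma 5.** *Let a link of width $t$ join a gadget $B$ to a gadget or hub $A$. Suppose that deleting the link separates a zero-field network containing $B$ from $A$. Then $\Pr(s_A\ne s_B)\le2\lambda^t$.*

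*Proof.* Fix all labels and all terminal spins outside the link, and sum over the $2t$ spins on the link. Dropping the factors $e$ of $A$ and $B$ changes the result by a factor between $e^{-2\iota}$ and $e^{2\iota}$. What remains is $\Xi\cdot(1+\theta a\alpha_0s_As_B)^t$, with $a\in\{\alpha,\alpha_0\}$. Here $\Xi$ is unchanged when all labels and spins on the side of $B$ are reversed. This reversal exchanges agreement and disagreement. So the odds of disagreement are at most $e^{4\iota}\lambda^t\le2\lambda^t$. ∎

**Lemma 6 (Simulation of a hub).** *For all $t,L\ge1$, there is a zero-field Ising model with $\mathrm{poly}(t,L)$ nodes, degree at most $d$, and couplings in $[-\beta,\beta]$, which has $t$ terminals of degree one whose law is pointwise within a factor $1\pm2^{-L}$ of $\overline\Pi_\alpha$.*

*Proof.* Take a central gadget with $tw$ terminals and attach $t$ identical arms. Each arm is a chain of $l$ gadgets with $2w$ terminals each, joined by links of width $w$. At the far end of each arm, mark one of the $w$ unused terminals. By Lemma 5, all labels agree except with probability $2tl\lambda^w$.

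Condition on all labels being $+1$. In one arm, let $Y_j$ be the spins on the $j$-th link for $j\le l$, and let $Y_{l+1}$ be the unused terminals. Given $Y_1$ in every arm, the arms are independent. Since $\Pi_{\alpha_0}$ is a product measure, $Y_j$ and $Y_{j+1}$ interact only through the factor $e$ of the $j$-th gadget. Hence each arm is a Markov chain with kernels
$$K_j(y,y')\propto e_j(y,y')\,\pi_j(y'),\qquad e^{-\iota}\le e_j\le e^{\iota},$$
where the probability measure $\pi_j$ does not depend on $y$.

It follows that $e^{-2\iota}\pi_j\le K_j(y,\cdot)\le e^{2\iota}\pi_j$. So each step contracts total variation distance by a factor $1-e^{-2\iota}\le1/2$. Whatever $Y_1$ is, the marked spin is therefore within $2^{-l}$ of its law under one fixed value of $Y_1$. Let $\alpha'$ be the mean of that law. Since $\pi_l=\Pi_{\alpha_0}$,
$$\alpha'\ge\alpha_0-(e^{2\iota}-1)\ge\alpha_0/2 .$$

The case in which all labels are $-1$ is symmetric and equally likely. Thus the marked spins are within total variation distance $2tl\lambda^w+t2^{-l}$ of $\overline\Pi_{\alpha'}$.

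Attach a leaf to each marked spin with coupling $\operatorname{artanh}(\alpha/\alpha')\le\beta$. This does not change the law of the other spins, and the leaves are within the same distance of $\overline\Pi_\alpha$. Taking $l=L+3t+1$ and a suitable $w=O(L+t)$ makes this distance at most $4^{-t}2^{-L}$. Since $\alpha\le1/2$, we have $\overline\Pi_\alpha\ge4^{-t}$, and the pointwise bound follows. ∎

**Step 1: the circuit.** One-way functions yield pseudorandom functions $\Phi_K:\{0,1\}^k\to\{0,1\}^k$ secure against polynomial-size oracle circuits (Goldreich, Goldwasser and Micali, 1986; Håstad et al., 1999). Let Enc be a binary code of length $m=O(k)$ for $2k$-bit messages. We take it to have polynomial-time encoding, and polynomial-time decoding from a fixed fraction $\eta>0$ of errors (Spielman, 1996).

For each key $K$, take a NAND circuit computing
$$\mathcal C_K(x)=\mathrm{Enc}(x,\Phi_K(x)).$$
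We may assume that it has distinct output wires and at most $S=\mathrm{poly}(k)$ wires. Assign a hub to each wire, with label $s$ representing the bit $(1+s)/2$.

Put $J_0=\operatorname{artanh}(\theta\alpha^2)$. After summing over the terminals, an edge of coupling $\pm\beta$ between two hubs contributes $1\pm\theta\alpha^2ss'\propto e^{\pm J_0ss'}$. Likewise, a field $\pm\operatorname{artanh}(\theta\alpha)$ on a terminal contributes $1\pm\theta\alpha^2s\propto e^{\pm J_0s}$. This field is at most $h$ in absolute value.

For a gate with input bits $y,y'$ and output bit $1-z$, consider
$$yy'-2(y+y')z+3z .$$
It is zero when the gate is correct and at least one otherwise. Let $\mathcal E$ be four times the sum of these penalties. As a function of the labels, $\mathcal E$ is quadratic, with integer coefficients of total size $O(S)$. By repeating edges and fields on fresh terminals, we give the labels a law proportional to
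$$\exp\big(-\lceil(S+k)/J_0\rceil J_0\,\mathcal E\big).$$
This law is within $2^{-k}$, in total variation, of the uniform law on correct computations. Finally, give every hub $k$ spare terminals. Each hub has $\mathrm{poly}(k)$ terminals.

**Step 2: making a constant fraction visible.** An *amplifier* is a complete binary tree of gadgets of height $H$. A gadget at height $j$ is joined to its parent by a link of width $t_0+j$. The parent of the root is a hub. Each leaf gadget has $t_0$ further terminals, and these are the visible nodes. We attach one amplifier to each of the $m$ output hubs, so that $p=mt_02^H$.

Amplifiers have zero field, so attaching them does not change the law of the hub labels. Given those labels, the amplifiers are independent. The visible spins of each have a law $\Gamma(\cdot\mid s)$ that depends only on the label $s$ of its hub, and not on $K$.

Given the label of a leaf and all other terminals, the leaf's visible spins have density at most $e^{2\iota}\le2$ with respect to $\Pi_{\pm\alpha_0}$. By Lemma 5 and Hoeffding's inequality, their majority differs from $s$ with probability at most
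$$\sum_{j\ge0}2\lambda^{t_0+j}+2e^{-\alpha_0^2t_0/2}\le\frac\eta{16}, \tag{10}$$
where we fix $t_0$ to be a sufficiently large odd constant. By symmetry, the bound holds for each value of $s$. The number of nodes in an amplifier is at most $\sum_{j\le H}2^{H-j}\mathrm{poly}(t_0+j)\le C2^H$.

Now replace every hub by the model of Lemma 6 with $L=S+k$. These models have at most $N_0=\mathrm{poly}(k)$ nodes in total, where $N_0$ does not depend on $K$ or $H$. Take $H=\lceil\log_2N_0\rceil$. For large $k$ we have $t_0+H\le k$, so the spare terminals suffice.

We obtain a law $P_K\in\mathcal G_{p,d}(\beta,h)$ with $p=\mathrm{poly}(k)$ and $N\le N_0+Cm2^H=O(p)$. The replacement changes each weight by a factor between $(1-2^{-L})^S$ and $(1+2^{-L})^S$. Hence $P_K$ is within total variation distance $O(2^{-k})$ of the following law $P_K^*$: draw $x$ uniformly, and pass each bit of $\mathcal C_K(x)$ independently through $\Gamma$.

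The terminal vectors of an amplifier form a Markov random field on a tree. Each has $O(t_0+H)=O(\log k)$ bits. So the conditional probability tables have $\mathrm{poly}(k)$ entries. A polynomial-size circuit with these tables built in samples $\Gamma$ to error $2^{-k}/m$.

**Step 3: the reduction.** Put $\varepsilon_0=\eta/(16t_0)$. Suppose a polynomial-time learner has error at most $\varepsilon_0p$ from $n=\mathrm{poly}(k)$ samples. Given an oracle $\mathcal O:\{0,1\}^k\to\{0,1\}^k$, proceed as follows.

1. Draw $x_1,\dots,x_n$ uniformly. Pass each $\mathrm{Enc}(x_j,\mathcal O(x_j))$ through $\Gamma$, and run the learner on the results to obtain $\widehat Y$.
2. Take the majority of $\widehat Y$ within each leaf, and then the majority over the leaves of each amplifier. Decode the resulting word to a pair $(x,y)$.
3. Accept if $x\notin\{x_1,\dots,x_n\}$ and $\mathcal O(x)=y$.

A uniformly random function is accepted with probability at most $2^{-k}$.

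Now let $\mathcal O=\Phi_K$. The simulated data are within total variation distance $O(n2^{-k})$ of $P_K^{\otimes n}$. Hence $\mathbb E\,W(Q,P_K^*)\le(\varepsilon_0+o(1))p$. Conditionally on the data and on $x_1,\dots,x_n$, couple $\widehat Y$ optimally with $Y^*\sim P_K^*$. Draw the input $x^*$ underlying $Y^*$ from its conditional law given $Y^*$. Then $x^*$ is uniform and independent of $x_1,\dots,x_n$.

Call a leaf *bad* if its majority in $\widehat Y$ differs from the corresponding bit of $\mathcal C_K(x^*)$. There are $p/t_0$ leaves. By (10), the expected fraction of bad leaves is at most
$$\eta/16+\varepsilon_0t_0+o(1)=\eta/8+o(1).$$
A bit of the word is wrong only if at least half of its leaves are bad. So the expected fraction of wrong bits is at most $\eta/4+o(1)$. By Markov's inequality, decoding returns $(x^*,\Phi_K(x^*))$ with probability at least $3/4-o(1)$.

Also, $x^*\in\{x_1,\dots,x_n\}$ with probability at most $n2^{-k}$. Thus $\Phi_K$ is accepted with probability at least $3/4-o(1)$, for every key. This contradicts pseudorandomness. ∎

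### S5 Proof of Theorem 4

As in MMS, we hide parities in disjoint blocks. To reach degree three, we use a signed version of the graph of Cai, Fürer and Immerman (1992).

**A parity cell.** Let $\mathcal K=\{e\in\{\pm1\}^3:e_1e_2e_3=1\}$. A cell has thirteen spins: $y_e$ for $e\in\mathcal K$, $z_{j,s}$ for $j\le3$ and $s=\pm1$, and terminals $v_1,v_2,v_3$. Join $y_e$ to $z_{j,e_j}$ with coupling $J$, and $z_{j,s}$ to $v_j$ with coupling $sJ$. Put the field $-h$ on each $y_e$. The terminals have degree two, and the other spins have degree three.

For $g\in\mathcal K$, the substitution $y_e\mapsto y_{ge}$, $z_{j,s}\mapsto z_{j,g_js}$, $v_j\mapsto g_jv_j$ preserves the energy. So the terminals have law $(1+\theta_0v_1v_2v_3)/8$ for some $\theta_0$.

Summing over $z_{j,s}$ gives a factor proportional to $1+\tanh^2(J)\,(sv_j(y+y')+yy')$, where $y$ and $y'$ are its other two neighbors. Hence, as $J\to0$,
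$$\theta_0=J^6\,\mathbb E\prod_{j=1}^3\sum_{e\in\mathcal K}e_jy_e+O(J^8)=8\tanh(h)\,(1-\tanh^2h)\,J^6+O(J^8).$$
Here the $y_e$ are independent with mean $-\tanh h$. They may be centered because $\sum_ee_j=0$, so the expectation is four times their third central moment. Fix $J\in(0,\beta]$ small enough that $\theta_0>0$.

**A parity block.** Chain $k-2$ cells, joining $v_3$ of each cell to $v_1$ of the next with coupling $\beta$. Let the $k$ unjoined terminals be visible. Their law is $2^{-k}(1+\vartheta\prod_jx_j)$, where $\vartheta=\theta_0^{k-2}\theta^{k-3}\in(0,1)$. Choose the largest $k$ with $\vartheta>8k\varepsilon$. For small $\varepsilon$, we have $k\ge8$ and $k=\Theta(\log(1/\varepsilon))$.

Let $b=\lfloor p/k\rfloor$, and let $\pi$ be a uniformly random list of $b$ disjoint $k$-subsets of $[p]$. Place a block on each subset and leave the other nodes isolated. The model has $N\le13p$. Its visible law $P_\pi$ has density $\prod_{B\in\pi}(1+\vartheta\chi_B)$ with respect to the uniform law $U$, where $\chi_B(x)=\prod_{j\in B}x_j$.

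**Queries reveal little.** The union of $j$ specified blocks is a uniformly random set of size $jk$. Also, $\binom p{jk}\ge\binom bj^k$. By Parseval's identity and the Cauchy–Schwarz inequality, every query $\phi$ satisfies, for large $p$,
$$\mathbb E_\pi\big|\mathbb E_{P_\pi}\phi-\mathbb E_U\phi\big|\le\sum_{j=1}^b\vartheta^j\binom bj\binom p{jk}^{-1/2}\le b^{2-k/2}+\vartheta^b\le2b^{2-k/2}.$$

Suppose $T/t\le b^{k/2-2}/12$. Let the oracle answer $\mathbb E_U\phi$ whenever that answer is permitted. For fixed coins of the algorithm, the run in which all answers are $\mathbb E_U\phi$ does not depend on $\pi$. By Markov's inequality, the actual run departs from it with probability at most $1/6$. Averaging over the coins, some fixed $Q$ is within $\varepsilon p$ of $P_\pi$ for at least half of all $\pi$.

Two independent lists share a block with probability at most $b^2/\binom pk=o(1)$. So there are $\pi$ and $\pi'$ with no common block and with $W(P_\pi,P_{\pi'})\le2\varepsilon p$. However, the 2-Lipschitz function $\sum_{B\in\pi}\chi_B$ has mean $b\vartheta$ under $P_\pi$ and mean zero under $P_{\pi'}$. Thus
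$$W(P_\pi,P_{\pi'})\ge b\vartheta/2\ge p\vartheta/(4k)>2\varepsilon p,$$
a contradiction. Therefore $T/t>b^{k/2-2}/12\ge p^{c\log(1/\varepsilon)}$ for large $p$. ∎
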